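\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setenumerate{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[A splitting theorem in all dimensions]{A splitting theorem for manifolds with nonnegative scalar curvature in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete Riemannian manifold with nonnegative scalar curvature is flat if it contains an area-minimizing hypersurface diffeomorphic to $\T^{n-1}\times\R$. There is no restriction on the dimension, and no spin or incompressibility assumption. Local and free boundary versions hold for flat hypersurfaces of linear volume growth. In contrast, we construct a $5$-manifold that does not split along a parabolic Ricci-flat area-minimizing hypersurface.
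\end{abstract}
\maketitle

\section{Introduction}

By the Cheeger--Gromoll theorem \cite{CG}, a line in a complete manifold of nonnegative Ricci curvature forces a product structure. In dimension three, M.~Anderson and L.~Rodr\'iguez \cite{AR} and G.~Liu \cite{Liu} showed that an area-minimizing surface can take the place of the line.

Under nonnegative scalar curvature, the topology of the minimizer matters. M.~Cai and G.~Galloway \cite{CaG} proved that a $3$-manifold is flat near an area-minimizing torus, and Cai \cite{Cai} extended the local splitting to closed hypersurfaces that carry no positive scalar curvature. The noncompact problem goes back to D.~Fischer-Colbrie and R.~Schoen \cite{FCS}. It was solved in dimension three by O.~Chodosh, M.~Eichmair and V.~Moraru \cite{CEM}: a complete orientable $3$-manifold with nonnegative scalar curvature that contains an absolutely area-minimizing cylinder is flat. H.~Hong and G.~Wang \cite{HW} proved the counterpart for half-cylinders and strips in manifolds with mean-convex boundary, and X.~Chai and Y.~Sun \cite{CS} gave a spectral version.

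In higher dimensions, the splitting theorems of J.~Zhu \cite{Zhu} and of J.~Chen and Hong \cite{CH} assume that the ambient manifold admits a proper map of nonzero degree to a model product. Chen and Hong point out the problem of finding a direct higher-dimensional generalization of \cite{CEM}, with hypotheses on the minimizer alone. For scalar curvature, we prove

\begin{theorem}\label{main}
Let $(M^{n+1},g)$, $n\ge2$, be a connected, orientable, complete Riemannian manifold with nonnegative scalar curvature. Assume that $M$ contains a properly embedded, homologically area-minimizing hypersurface $\Sigma$ diffeomorphic to $\T^{n-1}\times\R$. Then $(M,g)$ is flat. In fact, it is isometrically covered by $\Sigma\times\R$.
\end{theorem}

The minimizing property is defined in Section \ref{sec:min}. It is weaker than being absolutely area-minimizing. The manifold $M$ need not be spin, the torus need not be incompressible, and nothing is assumed about the geometry of $M$ at infinity.

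Stability implies that $\Sigma$ is flat, so Theorem \ref{main} is contained in the following local statement.

\begin{theorem}\label{local}
Let $(M^{n+1},g)$ be as above and let $\rho\in(0,\infty]$. Let $\Sigma$ be a connected, noncompact, properly embedded, two-sided hypersurface that is flat and has linear volume growth. If $\Sigma$ is homologically area-minimizing in its $\rho$-neighborhood, then the normal exponential map
\[
(\Sigma\times(-\rho,\rho),\ g_\Sigma+ds^2)\longrightarrow (M,g)
\]
is a local isometry onto this neighborhood.
\end{theorem}

\begin{theorem}\label{bdry}
Theorem \ref{local} remains true when $M$ has mean-convex boundary, provided that $\Sigma$ is minimizing in the free boundary sense and $\partial\Sigma$ is totally geodesic in $\Sigma$.
\end{theorem}

Theorem \ref{bdry} applies to flat $\T^{n-1}\times[0,\infty)$ and $\T^{n-2}\times[0,b]\times\R$. For $n=2$, stable half-cylinders and strips are automatically flat with geodesic boundary (see \cite{HS} and \cite[Section 2]{HW}), so it extends \cite[Theorem 1.1]{HW} to all dimensions.

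Some growth condition is necessary. If $\Sigma=\T^k\times\R^j$ with $j\ge3$ and $N\ge1$ is a nonconstant superharmonic function on $\Sigma$, then $g_\Sigma+N^2ds^2$ is a nonflat metric of nonnegative scalar curvature whose slices are all area-minimizing. We do not treat the case $j=2$, nor contact angles other than $\pi/2$.

One might expect that flatness can be weakened to Ricci-flatness, as long as the growth is subquadratic. Indeed, the stability inequality still forces such a hypersurface to be totally geodesic. This expectation is false.

\begin{theorem}\label{example}
There is a complete orientable $5$-manifold with nonnegative scalar curvature and a properly embedded, homologically area-minimizing hypersurface $\Sigma$ in it with the following properties. The hypersurface is Ricci-flat, with bounded curvature and volume growth of order $r^{4/3}$. The ambient scalar curvature is positive at points arbitrarily close to $\Sigma$.
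\end{theorem}

The proofs in \cite{CEM,HW} construct further minimizers near $\Sigma$ and use the classification of stable surfaces to control their topology. In higher dimensions there is no such classification, and minimizers may be singular. We construct no minimizers. Instead, a calibration of $\Sigma$ shows that on one side $W$ of $\Sigma$ the quadratic form
\[
Q_a(\psi)=\int_W 4|\nabla\psi|^2+(R+a^2)\psi^2-2a\int_\Sigma\psi^2
\]
is nonnegative for every $a>0$. If $W$ is not a product at depth $t$, one expects $Q_a$ to be positive by a margin of about $e^{-at}$. Our main estimate, Proposition \ref{key}, says that the margin is at most $e^{-ca}$ for every $W$, where $c>0$ does not depend on the geometry of $W$. Letting $a\to\infty$ gives the splitting up to a definite depth.

The main challenge in this estimate is that distant points of $\Sigma$ may be close to each other in $W$. No uniform neighborhood of $\Sigma$ then has to retract onto $\Sigma$, and the usual obstructions to positive scalar curvature do not apply. We remove these shortcuts. We extend the coordinate functions of $\Sigma$ as weighted minimal graphs, and stretch the metric only where these graphs are steep. This loses no weighted scalar curvature at all (Lemma \ref{trunc}), which is essential because the margin is exponentially small.

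The use of graphs comes from Schoen and Yau's treatment of the Jang equation \cite{SY}. Graph deformations were used in \cite{OAI} to shorten coordinate functions at a controlled cost in scalar curvature. Our prescribed mean curvature functions are modeled on Gromov's $\mu$-bubbles \cite{Gro}, and the topological input is the cube inequality, in the form proved by Y.~Bi and Zhu \cite{BZ}. The example combines Witten's bubble of nothing \cite{Wit} with a cutoff of Lohkamp type \cite{Loh}.

Section \ref{sec:stab} contains the facts we need on stability and on graphs. In Section \ref{sec:min} we define minimizing hypersurfaces and their calibrations. The main estimate is proved in Section \ref{sec:key}, Theorems \ref{main}--\ref{bdry} in Section \ref{sec:proof}, and Theorem \ref{example} in Section \ref{sec:ex}.

\section{Stability and weighted scalar curvature}\label{sec:stab}

All manifolds are smooth and oriented. We write $R$ for scalar curvature, $A$ for the second fundamental form of a hypersurface, and $H=\dv\nu$ for the mean curvature of a boundary with outward normal $\nu$. Compactly supported functions need not vanish on the boundary.

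\subsection{Stable hypersurfaces}

\begin{lemma}\label{stable}
Let $\Sigma$ be a complete, two-sided, stable minimal hypersurface in a manifold $M^{n+1}$ with $R\ge0$.
\begin{enumerate}
\item If $\Sigma$ is diffeomorphic to $\T^{n-1}\times\R$, then it is flat and has linear volume growth.
\item If $\Sigma$ is flat and has linear volume growth, then it is totally geodesic. This also holds in the free boundary case, if $\partial M$ is mean convex and $\partial\Sigma$ is totally geodesic in $\Sigma$. In that case $A_{\partial M}(\nu,\nu)=0$ along $\partial\Sigma$, where $\nu$ is the normal of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \cite{FCS}, $\Sigma$ has a positive Jacobi field $\phi$. The metric $g_\Sigma+\phi^2dt^2$ on $\Sigma\times\mathbb S^1$ is complete and has scalar curvature $R+|A|^2\ge0$. Every complete metric of nonnegative scalar curvature on $\T^n\times\R$ is flat, by \cite[Section 6]{GL} together with \cite{Kaz,CG}. Hence the totally geodesic slice $\Sigma$ is flat. It has two ends, so it is the product of a closed manifold and a line.

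(ii) We have $A_{\partial M}(\nu,\nu)=H_{\partial M}$ along $\partial\Sigma$. By the Gauss equation, stability reads
\[
\int_\Sigma(R+|A|^2)\psi^2+2\int_{\partial\Sigma}H_{\partial M}\psi^2\le2\int_\Sigma|\nabla\psi|^2 .
\]
Linear cutoff functions give the claim.
\end{proof}

Let $\Sigma$ be connected, complete, noncompact and flat, without boundary and of linear growth. It is a flat line bundle over a closed flat manifold, so it has a finite Riemannian cover $\T^{n-1}\times\R$. If $x$ is the coordinate on $\R$, the function $r=\sqrt{1+x^2}$ descends to $\Sigma$. We fix two objects.
\begin{itemize}
\item A smooth compactly supported function $v=v(r)$ with values in $[0,1]$ and $v=1$ on $\{r\le3\}$.
\item A proper embedding $\iota=(\iota_1,\dots,\iota_m):\Sigma\to\R^m$ which, on each end, is the product of an embedding of the cross-section and a linear ray. Different ends point in different directions. After scaling, $|\nabla\iota_j|\le\frac12$ and $|\nabla^2\iota_j|\le1$.
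\end{itemize}
A uniform neighborhood of $\iota(\Sigma)$ has a smooth retraction onto $\Sigma$ with bounded differential.

\subsection{Weighted scalar curvature}

A \emph{drift} is a smooth $1$-form $z$, which we identify with a vector field. Set
\[
R_z=R-2\dv z-|z|^2,\qquad H_z=H+z(\nu).
\]
For $z=2\,d\log\phi$ we have $R_z=R-4\phi^{-1}\Delta\phi$, which is Perelman's weighted scalar curvature. For $\psi$ compactly supported in the interior,
\begin{equation}\label{square}
\int 4|\nabla\psi|^2+R\psi^2=\int|2\nabla\psi-\psi z|^2+R_z\psi^2 .
\end{equation}

\begin{lemma}\label{coercive}
Let $W$ be connected and noncompact, and let $\int_W4|\nabla\psi|^2+p\psi^2+\int_{\partial W}q\psi^2$, with $p,q$ smooth, be nonnegative on $C_c^\infty(W)$. Then this form is coercive in the $H^1$-norm on $C_c^\infty(\Omega)$, for every precompact open $\Omega\subset W$.
\end{lemma}

\begin{proof}
Otherwise the form vanishes on a nonzero $\psi$ in the $H^1$-closure of $C_c^\infty(\Omega)$. Then $|\psi|$ minimizes the form on $W$ and solves its Euler--Lagrange equation. It vanishes on an open set, contradicting the strong maximum principle.
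\end{proof}

We use the following case of the cube inequality of Bi and Zhu \cite[Theorem B]{BZ}, which needs no spin assumption. Let $Z^{n+1}$ be compact and oriented, with $R+2\Delta f-|df|^2\ge\sigma$ for some smooth $f$. Suppose that there is a map $(Z,\partial Z)\to(\T^{n-1}\times[-1,1]^2,\partial)$ of nonzero degree. If $d_1,d_2$ are the distances between the preimages of opposite faces, then
\[
\sigma\le C_n(d_1^{-2}+d_2^{-2}).
\]
(Take $\lambda=\min\{0,\Lambda_{n+1}\}$ in their notation.)

\begin{lemma}\label{cube}
Let $D$ be a precompact open subset of the interior of an $(n+1)$-manifold, with $R_z\ge\sigma>0$ on $D$. Let $(\theta,f_1,f_2):D\to\T^{n-1}\times(-T,T)^2$ be a proper smooth map of nonzero degree with $|df_i|\le1$. Then $\sigma T^2\le C_n'$.
\end{lemma}

\begin{proof}
By \eqref{square}, the first Dirichlet eigenfunction $\phi$ of $-4\Delta+R$ on each component of $D$ satisfies $R-4\phi^{-1}\Delta\phi\ge\sigma$. Take $f=-2\log\phi$. Let $Z$ be the preimage under $(f_1,f_2)$ of a disc whose radius is a regular value in $(T/2,T)$. Truncate $f_1,f_2$ smoothly at height $T/3$ and apply the cube inequality.
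\end{proof}

\subsection{Graphs}

For a function $F$, write
\[
Y=\frac{\nabla F}{\sqrt{1+|\nabla F|^2}},\qquad \cM(F)=\dv Y+z(Y).
\]

\begin{lemma}\label{exist}
Let $U$ be a Riemannian manifold with a drift, $C\subset U$ compact, $\mu\in C^\infty(U)$ and $f\in C^\infty(\partial U)$. Assume that $H_z>|\mu|$ on $C\cap\partial U$. For all small $\epsilon>0$, and also for $\epsilon=0$ if $\mu=0$, there is a smooth function $F$ near $C$ with
\[
\cM(F)=\mu+\epsilon F,\qquad F=f\ \text{ on }\partial U.
\]
Moreover, for each small geodesic ball $B$ in the interior there is a number $\Lambda$, depending only on $g$ and $z$ on $B$, with the following property. If $B\subset C$ and $\pm\mu\ge\Lambda$ on $B$, then $\pm F\to-\infty$ uniformly on $\frac12B$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
Choose a compact smooth domain $U'$ containing a neighborhood of $C$. Extend $f$ to $U'$, and change $z$ away from $C$ so that $H_z>|\mu|$ on all of $\partial U'$. We use the continuity method with data $(t\mu,tf)$, $0\le t\le1$.

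The maximum principle bounds $|F|$. For small $\epsilon$ we have Serrin's condition $H_z>|t\mu+\epsilon tf|$, so the usual barriers bound $|\nabla F|$ on $\partial U'$ \cite[Chapter 14]{GT}. On the graph $S$ of $F$, the Jacobi equation for $\Theta=(1+|\nabla F|^2)^{-1/2}$ gives
\[
\Delta_S\Theta\le C\Theta+C|\nabla_S\Theta|,
\]
since the term $\epsilon F$ contributes with a favorable sign. Also $|\Delta_SF|\le C$ and $|\nabla_SF|^2=1-\Theta^2$. At an interior minimum of $\log\Theta-\lambda F$ we obtain $\lambda^2(1-\Theta^2)\le C(1+\lambda)$. A large $\lambda$ gives a global gradient bound, and standard elliptic theory yields $F$.

Let $B$ have radius $\varrho$, let $d$ be the distance from its center, and put $\varphi=(\varrho^2-d^2)^{-1}$. Then $|\cM(\varphi)|\le\Lambda-1$ on $B$ for some $\Lambda$. If $\mu\ge\Lambda$, then at a maximum of $F-\varphi$ we have $\Lambda+\epsilon F\le\cM(\varphi)\le\Lambda-1$. Hence $F\le\varphi-1/\epsilon$ on $B$. The other sign is symmetric.
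\end{proof}

The next two lemmas rest on one computation. On $\{dF\ne0\}$ put $q=|dF|$, $e=\nabla F/q$ and $b=\dv e+z(e)$. Let $\top$ refer to the level sets of $F$. The Gauss and Riccati equations give
\[
R=R^\top-2q\,\Delta^\top q^{-1}-|A|^2-(\dv e)^2-2e(\dv e).
\]
Since $\nabla_ee=\nabla^\top\log q$, it follows that
\begin{equation}\label{foliation}
R_z=R^\top_{\,z^\top-d^\top\log q}-|\nabla^\top\log q|^2-|A|^2-2e(b)-b^2 .
\end{equation}
For functions $\Theta\in(0,1]$ and $\xi$, define
\[
\tilde g=g+(\Theta^{-2}-1)\,e^\flat\otimes e^\flat,\qquad \tilde z=z+d\log\Theta+\xi e^\flat .
\]
Then $q$, $e$ and $A$ are multiplied by $\Theta$, and $b$ becomes $\tilde b=\Theta b+e(\Theta)+\Theta\xi$. The first term of \eqref{foliation} does not change. Therefore
\begin{equation}\label{change}
\begin{split}
\tilde R_{\tilde z}-R_z\ \ge\ &|\nabla^\top\log q|^2-|\nabla^\top\log(q\Theta)|^2\\
&+2e(b)+b^2-2\Theta e(\tilde b)-\tilde b^2 .
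\end{split}
\end{equation}

The first lemma is a weighted form of the Schoen--Yau identity \cite{SY}.

\begin{lemma}\label{stretch}
If $\cM(F)=\mu+\epsilon F$ with $\epsilon\ge0$, then $\tilde g=g+dF^2$ has a drift with
\[
\tilde R_{\tilde z}\ge R_z+(\mu+\epsilon F)^2-2|\nabla\mu| .
\]
\end{lemma}

\begin{proof}
Write $q=\tan\vartheta$, and take $\Theta=\cos\vartheta$ and $\xi=0$. The first line of \eqref{change} is nonnegative. Let $h=\cM(F)$, and let a prime denote differentiation along $e$. Then
\[
\tilde b=b\cos\vartheta-\vartheta'\sin\vartheta,\qquad h=b\sin\vartheta+\vartheta'\cos\vartheta .
\]
Hence $b^2+\vartheta'^2=\tilde b^2+h^2$ and $b'=\tilde b'\cos\vartheta+h'\sin\vartheta+\vartheta'^2$. The second line of \eqref{change} thus equals $\vartheta'^2+h^2+2h'\sin\vartheta$. Since $h'\ge-|\nabla\mu|$, the inequality holds on $\{dF\ne0\}$, and by continuity on its closure. Elsewhere $F$ is locally constant and $h=0$, so it is trivial.
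\end{proof}

The second lemma makes a minimal graph Lipschitz without changing the metric where the graph has small slope.

\begin{lemma}\label{trunc}
If $\cM(F)=0$, there are a smooth metric $\tilde g\ge g$ and a drift $\tilde z$, equal to $g$ and $z$ on $\{|dF|_g<1\}$, such that
\[
|dF|_{\tilde g}\le\sqrt2,\qquad \tilde R_{\tilde z}\ge R_z .
\]
\end{lemma}

\begin{proof}
Choose a smooth convex function $\omega(p)$ with $\omega=0$ for $p\le1$ and $\omega=p-2$ for $p\ge3$. Then $p-2\le\omega\le p\omega'\le p$. Put $p=q^2$ and $\Theta^{-2}=1+\omega(p)$, so that $|dF|^2_{\tilde g}=p/(1+\omega)\le2$. The quantity
\[
\gamma=-\frac{d\log\Theta}{d\log q}=\frac{p\omega'}{1+\omega}
\]
satisfies $\omega/(1+p)\le\gamma\le2$. The first line of \eqref{change} equals $(1-(1-\gamma)^2)|\nabla^\top\log q|^2\ge0$.

Choose $\xi$ so that $\tilde b=b/\Theta$. It vanishes where $q<1$, so $\tilde z$ is smooth. With $y=e(\log q)$, the equation $\cM(F)=0$ reads $b=-y/(1+p)$. The second line of \eqref{change} becomes
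\[
2b\,e(\log\Theta)-\omega b^2=\frac{y^2}{1+p}\Big(2\gamma-\frac{\omega}{1+p}\Big)\ge0 . \qedhere
\]
\end{proof}

\section{Area-minimizing hypersurfaces}\label{sec:min}

\begin{definition}
Let $\Sigma\subset M$ be properly embedded and two-sided, with $\partial\Sigma=\Sigma\cap\partial M$. We call $\Sigma$ \emph{homologically area-minimizing} in an open set $U$ if the following holds. For every precompact open $U'\subset U$ and every integral $(n+1)$-current $S$ with compact support in $U'$, the mass of $\llbracket\Sigma\rrbracket+\partial S$ in $U'\setminus\partial M$ is at least $|\Sigma\cap U'|$. If $\partial M\neq\emptyset$, we add the words \emph{in the free boundary sense}.
\end{definition}

Until the end of Section \ref{sec:proof} we assume $\partial M=\emptyset$. We work on one side of $\Sigma$.

\begin{definition}\label{collar}
A \emph{calibrated collar of depth $\rho$} is a connected Riemannian manifold $W$ with $R\ge0$ and boundary $\Sigma$ such that:
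\begin{enumerate}
\item $\Sigma$ is connected, complete, noncompact, flat, of linear growth, and totally geodesic;
\item for $t<\rho$, the closed $t$-neighborhood of each compact subset of $\Sigma$ is compact;
\item $W$ carries a measurable vector field $X$ with $|X|\le1$ and
\begin{equation}\label{cal}
\int_W\langle X,\nabla\varphi\rangle=\int_\Sigma\varphi\qquad\text{for all }\varphi\in C_c^\infty(W).
\end{equation}
\end{enumerate}
\end{definition}

\begin{lemma}\label{cover}
In the setting of Theorem \ref{local}, $\Sigma$ lifts to a separating hypersurface in a Riemannian cover of $M$. Both halves of the $\rho$-neighborhood of the lift are calibrated collars of depth $\rho$.
\end{lemma}

\begin{proof}
As in \cite{CEM,HW}, take the cover corresponding to the image of $\pi_1(\Sigma)$. Every loop in it is homotopic to a loop in the lift, which is two-sided. So every loop has intersection number zero with the lift, and the lift separates. We call it $\Sigma$ again. Let $W$ be one half of its $\rho$-neighborhood. Property (i) follows from Lemma \ref{stable}, and (ii) from completeness.

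Let $E\subset W$ be a compact region. The covering map is injective on $\Sigma$ and does not increase mass. Using the pushforward of $\pm\llbracket E\rrbracket$ as a competitor gives $|E\cap\Sigma|\le|\partial E\setminus\Sigma|$. By the coarea formula,
\[
\int_\Sigma|\varphi|\le\int_W|\nabla\varphi|\qquad\text{for }\varphi\in C_c^\infty(W).
\]
So $\nabla\varphi\mapsto\int_\Sigma\varphi$ has norm at most one on a subspace of the $L^1$ vector fields. The Hahn--Banach theorem gives $X$; this is Federer's duality \cite{Fed}.
\end{proof}

For a manifold $W$ with boundary and $a>0$, define
\[
Q_a(\psi)=\int_W4|\nabla\psi|^2+(R+a^2)\psi^2-2a\int_{\partial W}\psi^2 .
\]
On a calibrated collar, \eqref{cal} with $\varphi=\psi^2$ gives
\begin{equation}\label{Qcal}
Q_a(\psi)=\int_W|2\nabla\psi-a\psi X|^2+a^2(1-|X|^2)\psi^2+R\psi^2\ \ge0 .
\end{equation}

\section{Fill-ins of flat manifolds}\label{sec:key}

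The following estimate assumes nothing about the curvature or the topology of $W$.

\begin{proposition}\label{key}
Let $\Sigma^n$ be connected, complete, noncompact, flat and of linear growth, and let $\rho\in(0,1]$. There are $c\in(0,\rho/2)$ and $a_0$, depending only on $\Sigma$ and $\rho$, such that the following holds for $a\ge a_0$.

Let $W$ be a connected Riemannian manifold whose boundary is an open subset of $\Sigma$ containing $\{r\le e^a\}$. Assume that the metric is a product near $\partial W$, and that the closed $\rho$-neighborhood $K$ of $\{r\le e^a\}$ in $W$ is compact. Then some $\psi\in C_c^\infty(W)$ satisfies
\[
Q_a(\psi)<e^{-ca}\int_{\partial W}v\psi^2 .
\]
\end{proposition}

\begin{proof}
Choose $w\in(0,\rho/2)$ so that the retraction onto $\iota(\Sigma)$ is defined on its $4\sqrt m\,w$-neighborhood. Put
\[
c=w/30,\qquad \eta=\tfrac12e^{-ca}.
\]
Suppose that $Q_a(\psi)\ge2\eta\int_{\partial W} v\psi^2$ for all $\psi$. Throughout, ``$a$ large'' means large in terms of $\Sigma$ and $\rho$ only.

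\medskip\noindent\textbf{Step 1: attaching a collar.}
Choose connected open sets $K\subset\Omega'\Subset\Omega\Subset W$. By Lemma \ref{coercive}, for some $\epsilon_0>0$ the form $Q_a(\psi)-2\int_{\partial W}(\eta v+\epsilon_0)\psi^2$ is nonnegative on $C_c^\infty(\Omega)$. Its first eigenfunction $\phi>0$ gives a drift $z_0=2\,d\log\phi$ on $\Omega$ with
\[
R_{z_0}\ge-a^2,\qquad z_0(\nu)=a+\eta v+\epsilon_0\ \text{ on }\Omega\cap\partial W .
\]
Attach the product $\Sigma\times(0,\infty)$, with coordinate $s$, and let $O=\Omega'\cup(\Sigma\times(0,\infty))$. On the product define
\[
z_1=(a+\beta)\,ds+\eta e^{-2as}\,d\log r,\qquad \beta=\eta e^{-2as}\Big(v+\frac{s}{8r^2}\Big).
\]
Using $\Delta\log r=2r^{-4}-r^{-2}$ and $|\nabla\log r|\le r^{-1}$, we find for $s\ge0$ and $a\ge4$ that
\[
R_{z_1}+a^2\ \ge\ 2a\beta-\beta^2+\eta e^{-2as}\Big(\frac{3}{4r^2}-\frac4{r^4}\Big)>0 .
\]
Here we used $\beta\le a$, and $v=1$ on $\{r\le3\}$.

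Near $\Omega'\cap\partial W$ and for small $s<0$, we therefore have $R_{z_1}>-a^2$ and $(z_0-z_1)(\partial_s)>0$. Let $\zeta(s)$ decrease from $1$ to $0$ in this thin layer, and put $z=\zeta z_0+(1-\zeta)z_1$. Then
\[
R_z\ge\zeta R_{z_0}+(1-\zeta)R_{z_1}-2\zeta'\,(z_0-z_1)(\partial_s)\ge-a^2 .
\]
So $R_z\ge-a^2$ on all of $O$, and $z=z_1$ for $s>0$.

\medskip\noindent\textbf{Step 2: removing shortcuts.}
Let $G=K\cup((K\cap\partial W)\times[0,2])$, a compact subset of $O$. For $t>0$ let $O_t=O\setminus(\Sigma\times(t,\infty))$. Call a metric and a drift on $O$ \emph{standard above $t$} if they equal the product metric and $z_1$ for $s>t$.

Suppose that $(g,z)$ is standard above $t\ge0$. Let $t'=t+13/a$, and let $f$ be one of the functions $\iota_j$. We claim that there is a pair, standard above $t'$, whose metric is no smaller and whose $R_z$ is no smaller on $G$. Moreover, there is a smooth function $F$ near $G$, equal to $f$ for $s\ge t'$, with $|dF|\le2$ on $G$ in the new metric.

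By Lemma \ref{exist}, we can solve $\cM(F)=0$ on an arbitrarily large compact subset of $O_{t'}$, with $F=f$ on $\{s=t'\}$. The equation reads
\[
\mathcal L F:=\alpha^{ij}\nabla_{ij}F+z(\nabla F)=0,\qquad \alpha^{ij}=g^{ij}-\frac{F^iF^j}{1+|\nabla F|^2}.
\]
We estimate $\nabla F$ at a boundary point $(y_0,t')$ near $G$. Put $\varsigma=t'-s+|y-y_0|^2$, and define $b(\varsigma)$ by
\[
b(0)=0,\qquad b'=\tan\big(\tfrac a8\varsigma+\arctan\tfrac12\big).
\]
Then $b\to\infty$ at some $\varsigma_0<13/a$. The lens $\{\varsigma<\varsigma_0\}$ lies in the standard region, and we may assume that $F$ is defined on its closure.

Let $\bar F=f+b(\varsigma)$. For large $a$, the coefficients belonging to $\bar F$ satisfy
\[
\alpha^{ij}\varsigma_i\varsigma_j=\frac{|\nabla\varsigma|^2+|\nabla\varsigma\wedge\nabla f|^2}{1+|\nabla\bar F|^2}\le\frac{2}{1+b'^2}.
\]
We have $b''=\frac a8(1+b'^2)$ and $b'\ge\frac12$. Also $z(\partial_s)\ge a$, and the tangential part of $z$ has norm at most $1$. Hence, for large $a$,
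\[
\mathcal L\bar F\le\frac a4-ab'+C_n(1+b')<0 .
\]
The maximum principle gives $F\le f+b(\varsigma)$ on the lens, regardless of the size of $F$. Similarly $F\ge f-b(\varsigma)$. Thus $|\partial_sF|\le\frac12$ and $|dF|^2\le\frac12$ at $(y_0,t')$.

Now apply Lemma \ref{trunc}. The new pair agrees with the old one near $\{s=t'\}$. We keep it near $G$ and interpolate back to the old pair farther away. Finally, extend $F$ by $f$ and smooth it in a thin layer below $\{s=t'\}$. This proves the claim.

Apply the claim to $\iota_1,\dots,\iota_m$ in turn, and let $s_*=13m/a\le1$. The earlier gradient bounds persist because the metric only increases. We obtain a pair, again called $(g,z)$, with $R_z\ge-a^2$ on $G$. We also obtain a map into $\R^m$ that equals $\iota$ on $\{s=s_*\}$ and has differential at most $2\sqrt m$ on $G$. Where the retraction is defined, the composition is a map $\pi$ to $\Sigma$ with $|d\pi|\le C_0$, where $C_0$ depends only on $\Sigma$. Set
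\[
\sigma=\frac{\eta e^{-26m}}{16},\qquad L=1+\frac{32C_0^2}{\sigma}.
\]
Then $3L\le Ce^{ca}\le e^a$ for large $a$.

Let $\tau$ be the distance in $O_{s_*}$ from $\{r\le3L\}\times\{s_*\}$. A path of length less than $2w$ from this set stays in $G$, as one sees by projecting its part in the collar to $s=0$. Hence $\pi$ is defined on $\{\tau<2w\}$.

Pull back the cover $\T^{n-1}\times\R\to\Sigma$ to $\{\tau<2w,\ r\circ\pi<3L\}$, and call the result $U$. The map $\pi$ lifts to
\[
(\theta,x):U\to\T^{n-1}\times\R ,
\]
which is the identity on $\partial U$. We now regard $r=\sqrt{1+x^2}$ as a function on $U$. We have
\begin{equation}\label{Udata}
R_z\ge-a^2,\quad |dx|\le C_0\ \text{ on }U,\qquad H_z\ge a+\frac{26\sigma}{ar^2}\ \text{ on }\partial U .
\end{equation}
The set $Z=\{\tau\le w,\ |x|\le2L\}\subset U$ is compact.

\medskip\noindent\textbf{Step 3: stretching in depth.}
Let $T>0$ be arbitrary. Choose a smooth $\tau'$ with $\tau\le\tau'\le\tau+1/a$ and $|\nabla\tau'|\le2$, and put
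\[
E=\frac{2\sigma}{a^2r^2}\,e^{a\tau'/4}.
\]
For large $a$ we have $|\nabla\log E|\le\frac a2+C_0\le\frac34a$. On $\{\tau\ge w/2\}$ we have
\[
E\ge C^{-1}a^{-2}e^{(w/8-3c)a}\ge1 .
\]
Cover $Z\cap\{\tau=w\}$ by finitely many balls $\frac12B$, with each $B$ in the interior of $U$ and in $\{\tau\ge w/2\}$. Let $\Lambda\ge2a$ serve for all these balls in Lemma \ref{exist}.

Let $\chi:\R\to[0,1]$ be an even, smooth, compactly supported function equal to $1$ on $[-\Lambda,\Lambda]$. Let $\Phi(E)$ be the solution of
\[
2aE\,\Phi'=\chi(\Phi)(\Phi^2-a^2)
\]
that equals $a(1+E)/(1-E)$ for small $E$. It is nondecreasing, and $\Phi\ge\Lambda$ for $E\ge1$. The function $\mu_1=\Phi(E)$ satisfies $2|\nabla\mu_1|\le\frac34(\mu_1^2-a^2)$. Since $E\ge2\sigma/(a^2r^2)$,
\[
R_z+\mu_1^2-2|\nabla\mu_1|\ge\tfrac14(\mu_1^2-a^2)\ge2\sigma/r^2 .
\]
On $\partial U$ we have $\tau=0$, so $0<\mu_1\le a+4aE\le a+16\sigma/(ar^2)<H_z$ by \eqref{Udata}.

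Lemma \ref{exist} gives a solution $f_1$ of $\cM(f_1)=\mu_1+\epsilon f_1$ near $Z$, with $f_1=2T$ on $\partial U$. For small $\epsilon$,
\[
f_1<-T\quad\text{on }Z\cap\{\tau=w\}.
\]
By Lemma \ref{stretch}, after decreasing $\epsilon$ again, the metric $g_1=g+df_1^2$ has a drift with $R_z\ge\sigma/r^2$ on $Z\cap\{|f_1|\le T\}$.

\medskip\noindent\textbf{Step 4: stretching along the line.}
We now work with $g_1$ near the compact set $Z'=Z\cap\{f_1\le T\}$, which is disjoint from $\partial U$. Cover $Z'\cap\{|x|=2L\}$ by finitely many balls $\frac12B$ with $|x|\ge L$ on $B$. Choose a new $\Lambda\ge\sigma/C_0$ for these balls, and a corresponding $\chi$. Let $\Psi$ be the odd solution of
\[
4C_0\Psi'(x)=\chi(\Psi)\Big(\Psi^2+\frac{\sigma}{1+x^2}\Big).
\]
Then $\Psi(1)\ge\sigma/(8C_0)$, and $(1/\Psi)'\le-1/(4C_0)$ as long as $0<\Psi\le\Lambda$. By the choice of $L$, it follows that $\Psi\ge\Lambda$ on $[L,\infty)$, however large $\Lambda$ is.

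The function $\mu_2=\Psi(x)$ satisfies $\mu_2^2-2|\nabla\mu_2|\ge-\sigma/(2r^2)$. Solve $\cM(f_2)=-\mu_2+\epsilon f_2$ near $Z'$. For small $\epsilon$, we have
\[
\pm f_2>T\quad\text{on }Z'\cap\{x=\pm2L\},
\]
and $g_2=g_1+df_2^2$ has a drift with
\[
R_z\ge\frac{\sigma}{4r^2}\ge\frac{\sigma}{36L^2}\quad\text{on }D=Z\cap\{|f_1|<T,\ |f_2|<T\}.
\]

\medskip\noindent\textbf{Step 5: the degree.}
The closure of $D$ avoids $\partial U$, $\{\tau=w\}$ and $\{|x|=2L\}$. So $D$ is open, and
\[
(\theta,f_1,f_2):D\to\T^{n-1}\times(-T,T)^2
\]
is proper. Let $S=Z\cap\{f_1=t\}$ for a regular value $t\in(-T,T)$. The region $Z\cap\{f_1\ge t\}$ is a homology from $S$ to $Z\cap\partial U$, relative to $\{|x|=2L\}$. Hence $(\theta,x):S\to\T^{n-1}\times[-2L,2L]$ has degree $\pm1$. On $S\cap\{|x|=2L\}$ the functions $x$ and $f_2$ have the same sign. A linear homotopy from $x$ to $f_2$ shows that $(\theta,f_1,f_2)$ has degree $\pm1$.

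Since $|df_i|_{g_2}\le1$, Lemma \ref{cube} gives $\sigma T^2\le36C_n'L^2$. But $T$ was arbitrary, and $\sigma$ and $L$ do not depend on it. This is a contradiction.
\end{proof}

\section{Proof of Main Theorems}\label{sec:proof}

\begin{proposition}\label{product}
Let $W$ be a calibrated collar of depth $\rho$. There is $c_*>0$, depending only on $\Sigma$ and $\rho$, such that the $c_*$-neighborhood of $\Sigma$ is isometric to $\Sigma\times[0,c_*)$, and $X=-\partial_s$ there.
\end{proposition}

\begin{proof}
We may assume $\rho\le1$. Let $c$ be the constant of Proposition \ref{key} for $\rho/4$.

\medskip\noindent\textbf{Step 1: test functions.}
We claim that for every large $a$ there is $\psi\in C_c^\infty(W)$ with $Q_a(\psi)<e^{-ca}\int_\Sigma v\psi^2$.

Suppose not. Let $\Omega$ be a connected precompact open set containing the closed $\rho/2$-neighborhood of $\{r\le e^a\}$. By Lemma \ref{coercive}, the form $Q_a(\psi)-e^{-ca}\int_\Sigma v\psi^2$ is coercive on $\Omega$.

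Since $\Sigma$ is totally geodesic, in Fermi coordinates we have $g=g_0+O(\tau^2)$, where $g_0=d\tau^2+g_\Sigma$. On $\Omega$, replace $g$ by $g_0+\zeta(\tau/\epsilon)(g-g_0)$, where $\zeta=0$ near $0$ and $\zeta=1$ on $[1,\infty)$. These metrics are products near $\Sigma$ and converge to $g$ in $C^1$. Their scalar curvatures are uniformly bounded and equal $R$ outside a shrinking layer. The form therefore changes by $o(1)\|\psi\|_{H^1}^2$, and it is still nonnegative for small $\epsilon$. This contradicts Proposition \ref{key}, applied to $\Omega$.

\medskip\noindent\textbf{Step 2: the limit $a\to\infty$.}
Choose connected precompact open sets $\Omega_a$ that exhaust $W$ and contain the supports of these test functions. By \eqref{Qcal} and Lemma \ref{coercive}, the quotient $Q_a(\psi)/\int_\Sigma v\psi^2$ has a positive minimizer $\psi_a$ in the $H^1$-closure of $C_c^\infty(\Omega_a)$. The minimum $\lambda_a$ lies in $[0,e^{-ca})$, and
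\[
4\Delta\psi_a=(R+a^2)\psi_a\ \text{ in }\Omega_a,\qquad 4\partial_\nu\psi_a=(2a+\lambda_av)\psi_a\ \text{ on }\Omega_a\cap\Sigma .
\]
Normalize so that the maximum of $\psi_a$ on $\operatorname{spt}v$ is $1$. Then $Q_a(\psi_a)\le Ce^{-ca}$.

Write $\psi_a^2=e^{-au_a}$. The Harnack inequality on balls of radius $1/a$ gives, on each fixed compact set,
\[
|u_a(p)-u_a(p')|\le C\big(d(p,p')+1/a\big).
\]
A subsequence of $u_a$ therefore converges locally uniformly to a continuous function $u$, whose minimum on $\operatorname{spt}v$ is $0$. By \eqref{Qcal},
\[
\int_{\Omega_a}\big(a^2|\nabla u_a+X|^2+a^2(1-|X|^2)+R\big)e^{-au_a}\le Ce^{-ca}.
\]
It follows that
\begin{equation}\label{limit}
\nabla u=-X,\qquad|X|=1,\qquad R=0\qquad\text{on the open set }\{u<c\}.
\end{equation}

\medskip\noindent\textbf{Step 3: a minimal foliation.}
By \eqref{cal} and \eqref{limit}, $u$ is harmonic on $\{u<c\}$, with $\partial_\nu u=-1$ on $\Sigma$. In particular it is smooth there. Since $|\nabla u|=1$, its gradient is normal to $\Sigma$. Hence $\Sigma\cap\{u=0\}$ is nonempty, open and closed, and $u=0$ on $\Sigma$.

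Integrating along paths shows that $u\le d(\cdot,\Sigma)$ on the $c$-neighborhood $W_c$ of $\Sigma$. Thus \eqref{limit} holds on $W_c$. By Definition \ref{collar}(ii), the flow of $\nabla u$ from $\Sigma$ exists for all times less than $c$. It defines an injective local diffeomorphism $\Sigma\times[0,c)\to W_c$. By the same compactness property its image is closed in $W_c$, so it is onto. In these coordinates
\[
g=ds^2+g_s,\qquad X=-\partial_s,\qquad R=0,
\]
and every leaf is minimal because $\Delta u=0$.

\medskip\noindent\textbf{Step 4: the leaves are totally geodesic.}
Consider $g'=4\,ds^2+g_s$ on $\Sigma\times[0,c)$. Its leaves are minimal, so $-\frac12\partial_s$ satisfies \eqref{cal}. If $A$ is the second fundamental form of the leaves in $g$, then
\[
R_g=R_{g_s}-|A|^2,\qquad R_{g'}=R_{g_s}-\tfrac14|A|^2 .
\]
Hence $R_{g'}=\frac34|A|^2\ge0$, and $g'$ is a calibrated collar of depth $2c$. Steps 1--3, applied to $g'$, show that $R_{g'}=0$ for $s<c_*$, where $c_*\in(0,c)$ depends only on $\Sigma$ and $c$. Therefore $A=0$ and $g_s=g_\Sigma$ for $s<c_*$.
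\end{proof}

\begin{proof}[Proof of Theorem \ref{local} and Theorem \ref{main}]
Let $W$ be one of the two collars in Lemma \ref{cover}. Let $t_*\le\rho$ be the supremum of all $t$ such that the $t$-neighborhood of $\Sigma$ is the product $\Sigma\times[0,t)$, with $X=-\partial_s$ there. By Proposition \ref{product}, $t_*>0$.

Suppose that $t_*<\rho$. For $t<t_*$, the set $W\setminus(\Sigma\times[0,t))$ is a calibrated collar of depth $\rho-t_*$, with the same field $X$ and with boundary isometric to $\Sigma$. Proposition \ref{product} extends the product by an amount independent of $t$. This is a contradiction when $t$ is close to $t_*$. Hence $t_*=\rho$, and Theorem \ref{local} follows.

In Theorem \ref{main}, $\Sigma$ is two-sided because $\Sigma$ and $M$ are orientable. It is flat and of linear growth by Lemma \ref{stable}. Now take $\rho=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bdry}]
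A collar now has a second boundary face $P\subset\partial M$. This face is mean convex and meets $\Sigma$ orthogonally. By Lemma \ref{stable}, $A_P(\nu,\nu)=0$ along $\partial\Sigma$. We add these properties to Definition \ref{collar}, and the boundary integral in $Q_a$ is taken over $\Sigma$ only. Lemma \ref{cover} and \eqref{Qcal} hold as before. The double $D\Sigma$ is a complete flat manifold of linear growth, and we choose $r$ to be invariant under the reflection. Only Steps 1 and 3 of Proposition \ref{product} need further argument.

\emph{Step 1.} Since $A_P(\nu,\nu)=0$, there is a vector field $\xi$ tangent to $P$ with $\xi=-\nu$ and $\nabla_\xi\xi=0$ along $\Sigma$. In its flow coordinates we again have $g=g_0+O(\tau^2)$. The same cutoff makes the metric a product near $\Sigma$, and leaves $H_P\ge-o(1)$. By the trace inequality, for small $\epsilon$ the form
\begin{equation}\label{halfform}
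Q_a(\psi)+2\int_PH_P\psi^2-e^{-ca}\int_\Sigma v\psi^2
\end{equation}
is coercive on $\Omega$ for the new metric.

Double $\Omega$ along $P$. In Fermi coordinates the doubled metric is $dt^2+g_{|t|}$. Replace $|t|$ by a smooth, even, convex function $\beta(t)$ that equals $|t|$ outside a short interval. On this interval the scalar curvature is $O(1)+2H_P\beta''+O(|\beta|)\beta''$, and $\int\beta''=2$. As the interval shrinks, the form $Q_a(\psi)-e^{-ca}\int_{D\Sigma} v\psi^2$ of the smoothed double converges to the sum of \eqref{halfform} over the two halves, uniformly on bounded sets of $H^1$. So it is eventually nonnegative. Near $\Sigma$ the metric $g_t$ does not depend on $t$, so the product structure is preserved. This contradicts Proposition \ref{key} for $D\Sigma$.

\emph{Step 3.} The function $u$ now also satisfies the Neumann condition on $P$, and it is smooth away from the corner $\partial\Sigma$. Even reflection across $P$ gives a conormal problem with Lipschitz coefficients, so $u$ is $C^1$ up to the corner. As before, $u=0$ on $\Sigma$.

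The field $\nabla u$ is tangent to $P$. By Peano's theorem, each point of $\partial\Sigma$ is the initial point of an integral curve in $P$. Integral curves are geodesics because $|\nabla u|=1$, and they leave $\Sigma$ orthogonally. Thus the normal geodesics from $\partial\Sigma$ lie in $P$, and $u$ is the Fermi coordinate near $\Sigma$. In particular $u$ is smooth, and the flow argument applies, with $P=\partial\Sigma\times[0,c)$.

The mean curvature of $P$ is then that of $\partial\Sigma$ in the leaves, for both $g$ and $g'$. So Step 4 and the continuation argument are unchanged.
\end{proof}

\section{A Ricci-flat counterexample}\label{sec:ex}

Let $(\Sigma^4,h)$ be one of the complete Ricci-flat spaces constructed by Tian and Yau \cite{TY} on the complement of a smooth anticanonical curve in a del Pezzo surface. It has one end, the product of a ray with a circle bundle over $\T^2$. On this end $h$ is asymptotic, with all derivatives and faster than any power of $r$, to
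\[
dr^2+r^{2/3}g_{\T^2}+r^{-2/3}\vartheta^2 .
\]
Here $g_{\T^2}$ is flat and $\vartheta$ is a multiple of a connection form; see \cite[Section 3]{HSVZ}. In particular, $\Sigma$ has bounded curvature and volume growth $r^{4/3}$.

Let $p_k$ be the point $r=2^k$ on a fixed radial line, and put $\ell_k=2^{-k/3}$. The model shows that $(\Sigma,\ell_k^{-2}h,p_k)$ converges smoothly to a flat $\R^3\times\mathbb S^1$. It also shows that, for $y$ on the radial segment from $p_k$ to $p_{k+1}$,
\begin{equation}\label{vol}
|B_t(y)|\ge c\,\ell_k\,t\,\min(t,\ell_k^{-1})^2\qquad\text{for }\ell_k\le t\le\ell_k^{-3}.
\end{equation}

We insert into $\Sigma\times\R$ a sequence of half-infinite bubbles that start at heights tending to zero. A competitor can save area where a bubble starts. The next bubble starts lower and has a large cross-section, and it makes the competitor pay this area back.

\begin{lemma}\label{bubble}
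Let $B=\{|y|\le3\}\times\mathbb S^1\subset\R^3\times\mathbb S^1$. There are $\lambda,T>0$ and a compact connected $4$-manifold $B'$ with the following property. Let $h'$ be a scalar-flat metric on $B$ that is sufficiently $C^2$-close to $dy^2+\lambda^2d\theta^2$. Then $(B\times[0,\infty),h'+ds^2)$ can be replaced by a Riemannian manifold with $R\ge0$ that agrees with it near the boundary, such that:
\begin{enumerate}
\item it is the union of a compact cap, replacing $B\times[0,T]$, and a half-cylinder $(B'\times[T,\infty),h''+N^2ds^2)$;
\item $h''$ and $N$ are independent of $s$, and are uniformly comparable to a fixed metric and to $1$;
\item $|B'|\ge4|B|$, and $R>0$ somewhere within a uniformly bounded distance of $B\times\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K\subset\{|y|\le1,\ s\ge2\}\subset\R^4$ be a smooth closed convex set that equals $\{|y|\le1\}$ for $s\ge4$. Let $d$ be the distance from $K$. We remove the interior of $K\times\mathbb S^1$. The first two modifications below are independent of $s$ for $s\ge4$.

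\emph{Creating positive curvature.} Choose a smooth $u=u(d)>0$ with $u=1$ for $d\ge1$, and with $u'>0$ and $u''<-Cu'$ on $[0,1)$, where $C$ is large. For $h'$ close to the flat metric, $u$ is strictly superharmonic on $\{d<1\}$. So $u^{4/3}(h'+ds^2)$ has $R\ge0$, and $R>0$ on $\{d<1\}$. If $h'$ is close enough, we can interpolate from $h'$ to the flat metric on $\{\frac12\le d\le\frac34\}$ and keep $R>0$.

\emph{Closing the circle.} On $\{d\le\frac12\}$ the metric now has the form $dt^2+\gamma_t+\lambda^2w(t)^2d\theta^2$, with $t=0$ at $\partial K$. Its scalar curvature is uniformly positive and independent of $\lambda$. For small $t_0$, replace it on $[0,t_0]$ by
\[
dt^2+\gamma_{\beta(t)}+\lambda^2w(\beta(t))^2F(t/t_0)^2d\theta^2 .
\]
Here $\beta=0$ on $[0,t_0/4]$ and $\beta=t$ for $t\ge t_0/2$, with $|\beta'|\le C$ and $|\beta''|\le C/t_0$. The function $F$ is fixed, smooth, and a positive multiple of $\sin t$ near $0$. It equals $1$ on $[1,\infty)$ and has $F''<0$ on $(0,1)$. We also require $-F''\ge cF$ on $[0,\frac12]$ and $-F''\ge cF'$ on $[\frac14,1]$. The scalar curvature is
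\[
R_1-\frac2F\Big(\frac{F''}{t_0^2}+\frac{h_1F'}{t_0}\Big).
\]
The term $R_1$ is at least $-C/t_0$, and it is positive for $t\ge t_0/2$. The function $h_1$ is bounded and vanishes for $t\le t_0/4$. So $R>0$ when $t_0$ is small. Now choose $\lambda$ with $\lambda w(0)F'(0)=t_0$, so that the circle closes smoothly at $t=0$. Neither $u$ nor $t_0$ depends on $\lambda$ or $h'$.

\emph{Enlarging the cross-section.} Let $B'$ be the cross-section at large $s$. Choose a point of $B'$ in $\{0<d<\frac12\}$, and let $\varrho$ be the distance from it in $B'$. Put $\phi_\epsilon=\chi(\varrho)(\varrho^2+\epsilon^2)^{-7/8}$, where $\chi$ is a cutoff function with small support. Since $\dim B'=4$, the function $\phi_\epsilon$ is superharmonic on a fixed neighborhood of the point. Hence $\Delta\phi_\epsilon\le C$ uniformly in $\epsilon$.

For a small fixed $\kappa>0$ and every $b\in[0,1]$, the conformal factor $(1+\kappa b\phi_\epsilon)^{4/3}$ therefore keeps $R>0$ on the support of $\chi$. For $b=1$, the volume $\int_{B'}(1+\kappa\phi_\epsilon)^{8/3}$ tends to infinity as $\epsilon\to0$. Fix $\epsilon$ so that it exceeds $5|B|$. Finally, let $b=b(s)$ increase from $0$ to $1$ so slowly that $R$ stays positive there.
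\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Rescale $h$ at $p_k$ by a fixed multiple of $\ell_k^{-2}$, so that the limiting circle has length $2\pi\lambda$. For $k\ge k_0$ this gives disjoint domains $B_k\ni p_k$ to which Lemma \ref{bubble} applies. In $\Sigma\times\R$, replace each $B_k\times[s_k,\infty)$ by the rescaled bubble, where $s_k=\Lambda\ell_k$ and $\Lambda$ is a large constant. Denote its cross-section by $B_k'$. After renaming $T$, its cap occupies the heights $[s_k,s_k+T\ell_k]$.

The modifications are locally finite, and they are separated by unmodified regions whose widths tend to infinity. So the resulting manifold $M$ is smooth and complete. It has $R\ge0$, and $R>0$ at points within distance $O(\ell_k)$ of $\Sigma=\Sigma\times\{0\}$. Let $M_\pm$ be the two sides of $\Sigma$. We will show that
\begin{equation}\label{trace}
\int_\Sigma\varphi\le\int_{M_+}|\nabla\varphi|\qquad\text{for all compactly supported Lipschitz }\varphi\ge0 .
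\end{equation}
The same inequality is obvious on the product $M_-$. A compactly supported integral $5$-current is an integer-valued BV function. Applying the two inequalities to its absolute value shows that $\Sigma$ is homologically area-minimizing.

Let $\Sigma_k$ be $\Sigma$ with $B_j$ replaced by $B_j'$ for all $j>k$. Between the heights $s_k^-=s_{k+1}+T\ell_{k+1}$ and $s_k$, the manifold $M$ is a layer $\mathcal A_k=\Sigma_k\times[s_k^-,s_k]$. Its metric is $h_k+N^2ds^2$, with $N\ge c$. We claim that
\begin{equation}\label{layer}
\int_{(\Sigma_k\setminus B'_{k+1})\times\{s_k^-\}}\varphi\ \le\int_{(\Sigma_k\setminus B_k)\times\{s_k\}}\varphi+\int_{\mathcal A_k}|\nabla\varphi| .
\end{equation}
Granting this, we cross the heights of the $k$th cap by integrating $\partial_s\varphi$ over $\Sigma_k\setminus B_k=\Sigma_{k-1}\setminus B_k'$. Above $s_{k_0}$ we integrate to infinity in the same way. Adding these inequalities and letting $k\to\infty$ gives \eqref{trace}.

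To prove \eqref{layer}, let $\sigma$ be a function on $\mathcal A_k$ with values in $[0,1]$. Since $(1-\sigma)^2+\sigma\le1$,
\[
N|\nabla\varphi|\ge-(1-\sigma)\partial_s\varphi+c\sqrt\sigma\,|\nabla^\top\varphi| .
\]
Put $V=|B_k|$. For large $k$ we have $V\le|B_{k+1}'|$, because $|B_k|/|B_{k+1}|\to2^{4/3}<4$. For a set $E$ with $|E|\ge V$, write $\sigma_E=V\mathbf 1_E/|E|$. After an integration by parts in $s$, it suffices to find $\sigma$ that equals $\sigma_{B'_{k+1}}$ at the bottom of the layer, equals $\sigma_{B_k}$ at the top, and satisfies
\begin{equation}\label{transport}
\int_{\Sigma_k}\varphi\,\partial_s\sigma\le c\int_{\Sigma_k}\sqrt\sigma\,|\nabla^\top\varphi|\qquad\text{for almost every }s .
\end{equation}

Let $E\subset E'$ with $|E|\ge V$. Suppose that the averages of any function over $E$ and $E'$ differ by at most $P$ times the average of its gradient norm over $E'$. Then $\sigma=(1-b)\sigma_E+b\sigma_{E'}$ satisfies \eqref{transport} whenever
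\[
|b'(s)|\le cP^{-1}\sqrt{b|E'|/V}.
\]
So we can pass from $\sigma_E$ to $\sigma_{E'}$, or back, within a height $CP\sqrt{V/|E'|}$.

Join $B'_{k+1}$ to $B_k$ by a chain of sets of volume at least $V$, in which consecutive sets are nested and have comparable volumes. The first step passes to a neighborhood of $B_{k+1}'$ of size $C\ell_k$. This is uniformly bi-Lipschitz to a fixed connected domain scaled by $\ell_k$, so $P\le C\ell_k$. We continue with a Whitney chain of geodesic balls of $(\Sigma,h)$ along the radial segment, avoiding $B_j$ for $j>k$, and end with a ball of radius $C\ell_k$ containing $B_k$.

The chain has a bounded number of balls of each dyadic radius $t$ between $\ell_k$ and $\ell_k^{-3}$. Since $\Ric_h=0$, volume comparison and Buser's inequality \cite{Bus} give $P\le Ct$. We have $V\le C\ell_k^4$. By \eqref{vol}, the total height needed is at most
\[
C\ell_k+C\sum_{\ell_k\le t\le\ell_k^{-1}}\ell_k^{3/2}t^{-1/2}+C\sum_{\ell_k^{-1}\le t\le\ell_k^{-3}}\ell_k^{5/2}t^{1/2}\ \le\ C\ell_k ,
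\]
where the sums run over dyadic $t$ and $C$ is independent of $k$ and $\Lambda$. The layer has height at least $((1-2^{-1/3})\Lambda-T)\ell_k$, which is enough when $\Lambda$ is large. We keep $\sigma$ constant on the remaining heights. This proves \eqref{layer}, and with it the theorem.
\end{proof}

\end{document}
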